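\documentclass[11pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\mx}[1]{\lVert #1\rVert_{\max}}
\newcommand{\fr}[1]{\lVert #1\rVert_{F}}
\newcommand{\A}{\mathbf{A}}

\begin{document}
\title{Pseudo-Random Sign Matrices with\\ Universal Local Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much randomness a symmetric sign ($\pm1$) matrix needs in order to imitate a Wigner matrix at the level of individual eigenvalues. Using sums of products of shift-register sequences, we construct $n\times n$ sign matrices from $(\log n)^{O(1)}$ random bits, with every entry computable in time $(\log n)^{O(1)}$. We prove that they obey the local semicircular law down to the optimal scale, up to logarithmic factors, and that their local statistics are those of the Gaussian Orthogonal Ensemble: the sine process in the bulk, the Gaudin--Mehta law for the spacings, and the Tracy--Widom law at the edge. No computational hardness assumption is used.
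\end{abstract}

\begin{IEEEkeywords}
Pseudo-random matrices, universality, local semicircular law, Tracy--Widom law, limited independence.
\end{IEEEkeywords}

\section{Introduction}
\subsection{Wigner Matrices: Global and Local Universality}
The semicircular law \cite{wigner} describes the histogram of the eigenvalues of a large random symmetric matrix. The predictions that made random matrices useful in physics and statistics are much finer. Neighboring eigenvalues repel, their spacings follow the Gaudin--Mehta law \cite{mehta}, and the largest eigenvalue has Tracy--Widom fluctuations \cite{tw}. These \emph{local} laws were computed for Gaussian matrices and later proved for matrices with independent entries, including signs \cite{sosh,tv,eyy,beyy}. They are also observed in many systems with little or no randomness. Proving them for such systems is one of the long-standing aims of the theory.

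\subsection{Pseudo-random Matrices}
Soloveychik, Xiang and Tarokh proposed to judge a pseudo-random sign matrix by its spectrum. They obtained the semicircular law from dual BCH codes \cite{pw}, and introduced circulant matrices, described by about $2\log_2n$ bits, with the same limiting law \cite{sxt}. Chan \cite{chan} pointed out errors in the proof in \cite{sxt} and deduced the convergence from a theorem of Katz \cite{katz}. The resemblance of these circulant matrices to Wigner matrices is only global. All their eigenvalues but one come in equal pairs, so half of the spacings vanish.

Finer properties have required far more randomness. In \cite{st}, the spectral norm is bounded at nearly the Tracy--Widom scale when the entries are $k$-wise independent with $k$ of order $n^{2/3}$, and the Tracy--Widom law itself is examined numerically. For matrices formed from independently chosen codewords, the spectral distribution converges at a rate of about $n^{-1/4}$ \cite{ctx}.

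\subsection{Explicitness}
The number of random bits alone is not a meaningful measure here, since one can store a few typical matrices in a table or find them by exhaustive search. We therefore ask for a \emph{strongly explicit} construction: any requested entry must be computable from the seed in time polynomial in $\log n$. Such an algorithm cannot even read one row of the matrix, let alone examine its spectrum.

\subsection{Local Spectral Pseudo-randomness}
We give a strongly explicit construction with a seed of $(\log n)^{O(1)}$ bits and prove for it the main spectral theorems known for Wigner matrices. These are the local semicircular law, complete delocalization of eigenvectors, bulk universality at every fixed energy, the Gaudin--Mehta law, and the Tracy--Widom law. To our knowledge, neither bulk nor edge universality was known for any explicit ensemble of sign matrices generated from $n^{o(1)}$ bits.

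The matrix is built in about $\log_2n$ layers. The $j$-th layer flips a fraction $2^{-j}$ of the signs in a $k$-wise independent way. The proof has three parts.
\begin{enumerate}
\item If a fraction $q$ of the signs is flipped at random, the resolvent at bulk resolution $\eta$ is close in mean square to a polynomial of degree about $q/\eta$ in the flips. Such an approximation can be certified by multiplying it by the matrix, so it remains valid under limited independence.
\item Truly random flips of a fraction $q$ of the signs extend the local law from resolution $q$ to all finer resolutions. By the first part, each pseudo-random layer therefore improves the resolution by a factor of two.
\item The last layers act on the local statistics like a very small Gaussian perturbation. We show that it produces the universal laws, although its variance exceeds the critical one only by a power of $\log n$.
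\end{enumerate}

Several ideas are borrowed. Removing true randomness in stages goes back to Ajtai and Wigderson \cite{aw}; see also \cite{hlv} and the geometrically weighted sums of Kane \cite{kane}. The overall plan follows the three-step strategy of Erd\H{o}s, Schlein and Yau \cite{ey}, with a short-time comparison as in \cite{by}. In the second part we adapt the method of characteristics \cite{hl,vsw,ah} to sign flips. At the edge we use a matrix version of an argument of Bourgade \cite{bourgade}. In the bulk we reduce the problem to a matrix of polylogarithmic size and apply the theorem of Landon, Sosoe and Yau \cite{lsy}.

\subsection{Other Ensembles with Little Randomness}
Adhikari, Lemm and Yau \cite{aly} proved global laws for matrices generated by the skew-shift. Adhikari and Lemm \cite{al} reached the scales $n^{-\theta}$, $\theta<1/18$, with $O(n)$ random variables. Random regular graphs of fixed degree have Tracy--Widom edges \cite{hmy}, and a recent preprint establishes their bulk universality \cite{oai}. They use order $n\log n$ random bits. Wang, Lau and Zhou \cite{wlz} give deterministic polynomial-time algorithms that match the norm and moment bounds of free probability. These bounds do not resolve local statistics.

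Section \ref{s:not} fixes the notation and Section \ref{s:masks} recalls the sequences we use. The construction is given in Section \ref{s:con} and the main results in Section \ref{s:main}. Sections \ref{s:comp} and \ref{s:rel} discuss complexity and related models. The main proofs are in the Appendix.

\section{Notation}\label{s:not}
Let $S_n$ be the set of symmetric $n\times n$ matrices with entries $\pm n^{-1/2}$. The free positions of such a matrix form the set $\mathcal E=\{(i,j):0\le i\le j<n\}$. We put
\[
\ell=\lceil\ln n\rceil,\qquad b=\lceil\log_2n\rceil,\qquad \omega=\ell^{39}.
\]
The letters $c,C$ denote positive constants independent of $n$, the relation $\asymp$ means equality up to such constants, and $n$ is always large.

A real symmetric matrix $H$ has eigenvalues $\lambda_1\le\dots\le\lambda_n$, empirical distribution function $F_H$, and resolvent $G(z)=(H-z)^{-1}$. We write $\av{G}=n^{-1}\Tr G$. The operator, Frobenius and maximum-entry norms are $\|\cdot\|$, $\fr{\cdot}$ and $\mx{\cdot}$. The semicircular law has density $f_{sc}(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$, distribution function $F_{sc}$, and Stieltjes transform $m(z)=\int(x-z)^{-1}dF_{sc}(x)$. For $z$ in the upper half-plane,
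\[
\eta=\im z,\qquad \rho=\im m(z),\qquad w=n\eta\rho .
\]
Thus $w$ is roughly the number of eigenvalues seen by $G(z)$.

\section{Shift-Register Sequences and Masks}\label{s:masks}
\begin{definition}
A random array $\xi\in\{0,1\}^{\mathcal E}$ is a \emph{$(k,q)$-mask} if each entry equals $1$ with probability $q$ and any $k$ entries are independent. The mask is \emph{ideal} if all entries are independent. For $B\in S_n$, the matrix $B\oplus\xi\in S_n$ has entries $(-1)^{\xi(e)}B_e$.
\end{definition}

Fix a basis of $GF(2^{2b})$ over $GF(2)$. We identify the position $e=(i,j)$ with the field element whose coordinates are the binary digits of $i$ and $j$.

\begin{lemma}\label{l:mask}
Let $\varphi$ be a uniformly random polynomial of degree less than $k$ over $GF(2^{2b})$, and let $j\le b$. The product of the first $j$ coordinates of $\varphi(e)$ is a $(k,2^{-j})$-mask. The sum modulo $2$ of independent $(k,q_i)$-masks is a $(k,q)$-mask with $1-2q=\prod_i(1-2q_i)$.
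\end{lemma}
\begin{proof}
By interpolation, the values of $\varphi$ at $k$ distinct points are independent and uniform \cite{joffe}. Both claims follow by restricting to $k$ positions.
\end{proof}

If $\alpha$ is a primitive element, each coordinate of the sequence $r\mapsto\varphi(\alpha^r)$ is a sum of decimated Golomb sequences. It is the output of a linear-feedback shift register of length at most $2bk$.

\section{The Construction}\label{s:con}
Let $k=\ell^{C_0}$, where $C_0$ is an absolute constant. The proofs work with $C_0=4300$, a value we have not tried to optimize.

\begin{definition}
The seed consists of $b$ independent uniformly random polynomials $\varphi_1,\dots,\varphi_b$ of degree less than $k$ over $GF(2^{2b})$. Let $\xi_j(e)$ be the product of the first $j$ coordinates of $\varphi_j(e)$. The pseudo-random matrix $\A_n\in S_n$ has entries
\begin{equation}\label{e:def}
(\A_n)_e=\frac1{\sqrt n}\,(-1)^{\xi_1(e)+\xi_2(e)+\dots+\xi_b(e)},\qquad e\in\mathcal E.
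\end{equation}
\end{definition}

We call $\xi_j$ the $j$-th \emph{layer} and write $\A^{(j)}$ for the matrix built from the first $j$ layers.

\section{The Spectra of the Pseudo-random Matrices}\label{s:main}
\subsection{The Gaussian Ensemble and Its Local Laws}
A matrix $W$ from the Gaussian Orthogonal Ensemble (GOE) is symmetric with independent centered Gaussian entries, of variance $1/n$ off the diagonal and $2/n$ on it. We recall its classical properties.

\begin{lemma}[\cite{mehta,tw,agz,dg}]\label{l:goe}
For the GOE the following hold.
\begin{enumerate}
\item Locally uniformly in $E\in(-2,2)$, the correlation functions of the points $nf_{sc}(E)(\lambda_i-E)$ converge to those of the process $\mathrm{Sine}_1$.
\item The correlation functions of the points $n^{2/3}(\lambda_i-2)$ converge to those of the process $\mathrm{Airy}_1$, whose largest point has the Tracy--Widom law $\mathrm{TW}_1$. The expected number of these points above $r\ge0$ is at most $Ce^{-cr}$.
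\end{enumerate}
\end{lemma}

Both limits are Pfaffian processes with locally bounded kernels. Their counts in bounded intervals therefore have exponential moments, and the method of moments applies to their linear statistics. The probability $\Pi(s)$ that $\mathrm{Sine}_1$ has no point in $(0,s)$ is smooth in $s$, and $F_{GM}(s)=1+\Pi'(s)$ is the Gaudin--Mehta distribution function.

\subsection{Spectrum of the Layered Construction}
\begin{theorem}\label{t:local}
With probability at least $1-e^{-\ell^2}$, the resolvent of $\A_n$ satisfies
\begin{equation}\label{e:ll}
|\av{G(z)}-m(z)|\le\frac{\ell^{13}}{n\eta},\qquad \mx{G(z)-m(z)}\le\ell^{13}\sqrt{\frac{\rho}{n\eta}}
\end{equation}
for all $z$ with $w\ge\omega$, and moreover
\begin{equation}\label{e:cons}
\sup_x|F_{\A_n}(x)-F_{sc}(x)|\le\frac{C\omega}{n},\qquad \|\A_n\|\le2+\frac{\omega^{15}}{n^{2/3}},\qquad \|\mathbf v\|_\infty^2\le\frac{2\omega}{n}
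\end{equation}
for every unit eigenvector $\mathbf v$.
\end{theorem}
\begin{proof}
See Appendix \ref{a:main}.
\end{proof}

Up to the powers of $\ell$, these are the optimal bounds for Wigner matrices \cite{eyy}. Our main result identifies the fluctuations.

\begin{theorem}\label{t:univ}
As $n\to\infty$, the eigenvalues of $\A_n$ have the following properties.
\begin{enumerate}
\item For every $E\in(-2,2)$, the points $nf_{sc}(E)(\lambda_i-E)$ converge in distribution to $\mathrm{Sine}_1$.
\item The points $n^{2/3}(\lambda_i-2)$ converge in distribution to $\mathrm{Airy}_1$, and $n^{2/3}(\lambda_n-2)$ converges in distribution to $\mathrm{TW}_1$.
\item The unfolded spacings $g_i=nF_{sc}(\lambda_{i+1})-nF_{sc}(\lambda_i)$ satisfy
\begin{equation}\label{e:gm}
\sup_{s\ge0}\Big|\frac1n\#\{i<n:g_i\le s\}-F_{GM}(s)\Big|\to0\quad\text{in probability.}
\end{equation}
\end{enumerate}
In the first two statements, all moments of smooth compactly supported linear statistics converge as well.
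\end{theorem}
\begin{proof}
See Appendix \ref{a:main}.
\end{proof}

Adding a suitable constant to $\varphi_1$ replaces $\A_n$ by $-\A_n$, so the same holds at the lower edge. Statement (\ref{e:gm}) concerns a single matrix: all but a vanishing fraction of the seeds produce a matrix whose own spacing histogram is close to the Gaudin--Mehta law.

\section{Algorithmic Complexity of the Construction}\label{s:comp}
The seed has $2b^2k=(\log n)^{O(1)}$ bits. A representation of the field can be found deterministically in time polynomial in $b$ \cite{shoup}. After that, one entry of (\ref{e:def}) costs $O(bk)$ field operations. The construction is thus strongly explicit. The remaining randomness can be removed at a quasi-polynomial cost.

\begin{corollary}
A deterministic algorithm running in time $\exp((\log n)^{O(1)})$ outputs a matrix in $S_n$ that satisfies the first two bounds in (\ref{e:cons}) up to an additive error $n^{-2}$, and whose empirical spacing distribution converges to $F_{GM}$.
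\end{corollary}
\begin{proof}
For every seed, compute the eigenvalues to accuracy $n^{-4}$. Among the seeds whose computed eigenvalues satisfy the two bounds up to $n^{-3}$, choose one whose spacing distribution is closest to the average over all seeds, in the L\'evy metric and up to an error $1/n$. By Theorems \ref{t:local} and \ref{t:univ}, almost all seeds pass the test and have a spacing distribution within $o(1)$ of $F_{GM}$. Hence the average, and then the chosen distribution, is within $o(1)$ of $F_{GM}$.
\end{proof}

\section{Related Models}\label{s:rel}
The first layer alone gives a matrix with $k$-wise independent uniform signs, called a pseudo-Wigner matrix in \cite{pw}. Our method also applies to these matrices, at the price of a much larger $k$.

\begin{corollary}\label{c:pw}
Let a random matrix in $S_n$ have $k$-wise independent uniform signs. If $k\ge\ell^{C_0}n^{1/3}$, it satisfies part 2 of Theorem \ref{t:univ}. If $k\ge\ell^{C_0}n$, it satisfies part 1.
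\end{corollary}
\begin{proof}
See Appendix \ref{a:main}.
\end{proof}

Thus the Tracy--Widom law needs only about the square root of the independence used in \cite{st} to bound the norm. The layers of (\ref{e:def}) are what reduce $k$ from a power of $n$ to a power of $\log n$.

\section{Conclusions}
A strongly explicit sign matrix with a polylogarithmic seed can have the local spectrum of a Wigner matrix, both in the bulk and at the edge. Our result is asymptotic, and the exponent $C_0$ is far too large to give guarantees at practical sizes. We leave open whether $O(\log n)$ bits suffice, as they do for the global law, and whether the deterministic algorithm can be made polynomial.

\appendix
An event holds \emph{with very high probability} (w.v.h.p.) if its probability is at least $1-\exp(-c\ell^8)$. Intersections of $n^C$ such events are again of this kind. We often use the Ward identity $\sum_y|G_{xy}|^2=\im G_{xx}/\eta$, which also gives $\mx{G^2}\le\max_x\im G_{xx}/\eta$.

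\subsection{Results from the Literature}
\begin{lemma}[Theorem 2.2 of \cite{lsy}]\label{l:lsy}
Fix $\varepsilon>0$. Let $V$ be a deterministic diagonal $N\times N$ matrix with $\|V\|\le N^C$, and put $m_V(z)=N^{-1}\Tr(V-z)^{-1}$. Suppose that
\[
c\le\im m_V(x+iy)\le C\qquad\text{for }|x|\le\bar g,\quad g\le y\le10,
\]
where $N^{\varepsilon-1}\le g\le N^{-\varepsilon}$ and $\bar g\le N^{-\varepsilon}$. Let $gN^\varepsilon\le s\le N^{-\varepsilon}\bar g^2$ and $|E'|\le\bar g/2$. Let $f_s$ be the density whose Stieltjes transform solves $m_s(z)=m_V(z+sm_s(z))$. Consider the eigenvalues $\lambda_i$ of $V+\sqrt s\,W_N$, with $W_N$ from the $N\times N$ GOE. Then the correlation functions of the points $Nf_s(E')(\lambda_i-E')$, tested against a fixed smooth compactly supported function, differ by $o(1)$ as $N\to\infty$ from those of the GOE at $E'$, scaled by $Nf_{sc}(E')$.
\end{lemma}

We use Freedman's inequality in the following form \cite{vdg}. A martingale started at zero, with jumps at most $J$ and predictable quadratic variation at most $V$, stays below $\ell^8(J+\sqrt V)$ in modulus w.v.h.p. We also use Gaussian concentration, the Gaussian Poincar\'e inequality, and two facts about a matrix $Y$ of independent standard Gaussians \cite{versh}. For deterministic symmetric $T$, Chevet's inequality gives $\E\|TYT\|\le C\|T\|\fr{T}$. By the Hanson--Wright inequality, every entry of $Y^\top TY-\Tr T$ is w.v.h.p. at most $\ell^8\fr{T}$ in modulus.

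\subsection{Resolvents under Limited Independence}
\begin{lemma}\label{l:transfer}
Fix $B\in S_n$ and $0<q\le1/2$, and let $G$ be the resolvent of $H=B\oplus\xi$. Let $p\le2\ell^3$, and let $z_1,\dots,z_p$ satisfy $|z_i|\le n^3$ and $|\im z_i|\ge n^{-2}$. Suppose that for the ideal mask, w.v.h.p.,
\begin{equation}\label{e:trhyp}
\mx{G(z_i)}\le M,\qquad \frac qn\fr{G(z_i)}^2\le\kappa\qquad(i\le p),
\end{equation}
where $1\le M\le n^{1/4}$. Let $k\ge\ell^{21}(\kappa+M^4)$.
\begin{enumerate}
\item[(a)] Replacing the ideal mask by any $(k,q)$-mask changes the expectation of each product $\prod_{i\le p}G(z_i)_{x_iy_i}$ by at most $e^{-\ell^5}$.
\item[(b)] Let $Z$ be an affine function of the entries of $G(z_1)$ and $G(\bar z_1)$ with coefficients at most $n^C$. If $|Z|\le1$ w.v.h.p. for the ideal mask, then $\mathbb P(|Z|>e^{1/\ell})\le2e^{-2\ell^2}$ for any $(k,q)$-mask.
\end{enumerate}
\end{lemma}
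\begin{proof}
Write $\E_0$ and $\E_1$ for expectation under the ideal and the given mask. Put $r=\ell^5$ and $F=G(z_1)\otimes\dots\otimes G(z_p)$. Expand $F=\sum_{S\subset\mathcal E}\hat F(S)\psi_S$ in the $\E_0$-orthonormal basis $\psi_S=\prod_{e\in S}(\xi(e)-q)/\sqrt{q(1-q)}$. With $D_eF=\sqrt{q(1-q)}\,(F|_{\xi(e)=1}-F|_{\xi(e)=0})$, Parseval's identity gives
\begin{equation}\label{e:pars}
\sum_S|S|(|S|-1)\cdots(|S|-r+1)\fr{\hat F(S)}^2=\E_0\sum_{e_1,\dots,e_r\ \mathrm{distinct}}\fr{D_{e_1}\cdots D_{e_r}F}^2 .
\end{equation}

\emph{Step 1: $F$ is close to a polynomial of low degree.} Suppose (\ref{e:trhyp}) holds for $H$. Let $H'$ differ from $H$ in at most $r$ positions, by at most $2n^{-1/2}$ in each. The identity $G'-G=-G(H'-H)G'$ gives first $\mx{G'}\le2M$ and then
\[
|G'_{xy}|\le\Gamma_{xy}:=|G_{xy}|+8rM^2n^{-1/2}.
\]
The majorant $\Gamma$ does not depend on the positions. The number $\gamma=\max_i\fr{\Gamma(z_i)}^2$ satisfies $\gamma\le n^3$ and $q\gamma/n\le128r^2(\kappa+M^4)$.

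An entry of $D_{e_1}\cdots D_{e_r}F$ is at most $(4q/n)^{r/2}$ times the supremum, over such $H'$, of the corresponding mixed derivative. Differentiation in the position $(i,j)$ replaces one factor $G'_{xy}$ by $-G'_{xi}G'_{jy}$ or by $-G'_{xj}G'_{iy}$. So the mixed derivative is a sum over at most $(2(p+r))^r\le(4r)^r$ patterns. Each pattern is a product of $p+r$ resolvent entries, in which each of the $2p$ outer indices and each of the $2r$ endpoints of $e_1,\dots,e_r$ occurs exactly once. Its squared majorant, summed over all these indices, is thus at most $\gamma^{p+r}$. By Cauchy--Schwarz, the sum on the right of (\ref{e:pars}) is at most
\[
(4r)^{2r}(4q/n)^r\gamma^{p+r}\le n^{3p}\big(Cr^4(\kappa+M^4)\big)^r .
\]
When (\ref{e:trhyp}) fails, this sum is at most $n^{2r+5p}\le e^{3\ell^6}$, so that event contributes at most $1$ to the expectation. Let $P$ be the part of $F$ of degree at most $d=\lfloor k/2\rfloor-p$. Since $d-r\ge k/3$ and $r^4=\ell^{20}$,
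\[
\E_0\fr{F-P}^2\le2n^{3p}(C/\ell)^r\le e^{-3r}.
\]

\emph{Step 2: the approximation has a certificate of low degree.} The inverse $U=\bigotimes_i(H-z_i)$ of $F$ has degree at most $p$ in $\xi$. Hence $\fr{1-UP}^2$ has degree at most $k$, and its expectation is the same under both masks. We have $F-P=F(1-UP)$ and $1-UP=U(F-P)$, with $\|F\|\le n^{2p}$ and $\|U\|\le(2n^3)^p$. Therefore
\[
\E_1\fr{F-P}^2\le n^{4p}\,\E_0\fr{1-UP}^2\le n^{11p}e^{-3r}.
\]
As $\E_1P=\E_0P$, part (a) follows.

For (b), note that (\ref{e:trhyp}) also holds at $\bar z_1$. Expand $|Z|^{2\ell^3}$ and apply (a). This gives $\E_1|Z|^{2\ell^3}\le\E_0|Z|^{2\ell^3}+n^{C\ell^3}e^{-\ell^5}\le2$, and Markov's inequality completes the proof.
\end{proof}

\subsection{Propagation of the Local Law}
\emph{Coordinates.} Write $m(z)=e^{-u/2+i\theta}$ with $u>0$ and $0<\theta<\pi$. We call $u$ the \emph{depth} of $z$. Put $\chi(u)=2\cosh(u/2)$ and $a=\rho/\eta=\int|x-z|^{-2}dF_{sc}(x)$. From $z=-m-1/m$ we get
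\begin{equation}\label{e:geo}
\re z=-\chi(u)\cos\theta,\quad \eta=2\sinh(u/2)\sin\theta,\quad w=n(1-e^{-u})\sin^2\theta,\quad a=\frac1{e^u-1}.
\end{equation}
In particular $|m|^2\le a\le\min(1/u,1/\eta)$ and $|m|\le\min(1,1/\eta)$. On a vertical line, $u$ increases with $\eta$, and $w$ increases from $0$ to $n$. We measure the error in the local law by
\[
X=(G-m)/\rho,\qquad\Delta=\av{X}.
\]

\begin{definition}
A matrix is \emph{$(\Lambda,v)$-regular} if
\begin{equation}\label{e:reg}
|\Delta|\le\Lambda/w,\qquad \mx{X}\le\Lambda/\sqrt w
\end{equation}
for all $z$ with $w\ge\omega$ and $u\ge v$. It is \emph{regular} if it is $(\ell^{13},0)$-regular and has norm at most $n$.
\end{definition}

With $\Lambda=\ell^{13}$, the bounds (\ref{e:reg}) are (\ref{e:ll}). They hold automatically if $\|H\|\le n$, $|z|\ge n^3$ and $w,\Lambda\ge1$, because then $\|G-m\|\le3n/|z|^2$. On the set $\{|z|\le n^3,\ w\ge1/20\}$, all the functions of $z$ we consider are $n^C$-Lipschitz. It therefore suffices to prove bounds there, with a little slack, on a net of $n^C$ points.

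\begin{lemma}\label{l:cons}
A regular matrix satisfies the first and third bounds in (\ref{e:cons}). For all $z$ in the upper half-plane it also satisfies
\begin{equation}\label{e:micro}
\im G_{xx}\le2\rho+\frac{2\omega}{n\eta},\qquad \mx{G}\le2+\frac{2\omega}{n\eta}.
\end{equation}
\end{lemma}
\begin{proof}
If $w\ge\omega$, then $\mx X\le1$ gives (\ref{e:micro}). Otherwise, move up to the point where $w=\omega$. Since $\eta\im G_{xx}$ increases with $\eta$, it is at most $2\omega/n$ along the way. Integrating $\mx{G^2}\le2\omega/(n\eta^2)$ gives the second bound in (\ref{e:micro}). The bound on eigenvectors follows from $|\mathbf v_x|^2\le\eta\im G_{xx}(\lambda+i\eta)$ as $\eta\to0$.

For the distribution function we use Pleijel's argument. For real $d\ne0$,
\[
\Big|\frac\pi2\operatorname{sgn}d-\int_\eta^\infty\re\frac{dy}{d-iy}-\re\frac{\eta}{d-i\eta}\Big|=\Big|\arctan\frac\eta d-\frac{\eta d}{d^2+\eta^2}\Big|\le\frac{C\eta^2}{d^2+\eta^2}.
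\]
Put $d=\lambda-x$, choose $\eta$ with $w(x+i\eta)=\omega$, and integrate in $\lambda$ against $dF_H$ and $dF_{sc}$. We obtain
\[
n|F_H(x)-F_{sc}(x)|\le Cn\int_\eta^\infty|\av{G(x+iy)}-m(x+iy)|\,dy+C\omega\le C\ell^{14}+C\omega.\qedhere
\]
\end{proof}

\emph{Two flows.} In the \emph{flip flow} on $S_n$, every position changes sign independently at rate $1/4$. Running it for time $t$ applies the ideal mask with $1-2q=e^{-t/2}$. The \emph{Gaussian flow} is the Ornstein--Uhlenbeck process whose value at time $t$ is distributed as $e^{-t/2}H_0+\sqrt{1-e^{-t}}\,W$. Let $J_e$ be the symmetric matrix with ones at $e$ and at its mirror image and zeros elsewhere, and let $\partial_e$ be the derivative in the direction $J_e$. The generators are
\begin{equation}\label{e:gen}
\mathcal L_F\Phi=\frac14\sum_e\big[\Phi(H-2H_eJ_e)-\Phi(H)\big],\qquad
\mathcal L_G=\sum_e\Big(-\frac{H_e}2\partial_e+\frac{c_e}{2n}\partial_e^2\Big),
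\end{equation}
where $c_e=2$ on the diagonal and $c_e=1$ elsewhere.

A \emph{characteristic} is a path $z_t$ along which $\theta$ is constant and $\dot u=-1$. Along it,
\[
\dot z=-m-z/2,\qquad \dot m=m/2,\qquad\dot\rho=\rho/2,\qquad\dot w=-aw .
\]
Below, $X_t$ and $\Delta_t$ are evaluated at $(H_t,z_t)$, and $H_0$ is deterministic.

\begin{lemma}\label{l:inc}
Consider either flow and a characteristic on $[0,T]$ with $w_T\ge1/20$. Put $I=\int_0^Ta\,dt=\ln(w_0/w_T)$. Let $1\le Q\le|m|/\rho$, and let $\tau$ be the first time at which $\mx{X_t}\ge Q$. Then w.v.h.p., for all $t\le\min(\tau,T)$,
\begin{align}
\Big|\Delta_t-\Delta_0-\int_0^t\Delta\av{G^2}\,ds\Big|&\le C\ell^8Q^2\,\frac{I+\sqrt I+n^{-1/2}}{w_t},\label{e:inc1}\\
\mx{X_t-X_0}&\le2Q\int_0^ta|\Delta|\,ds+C\ell^8\,\frac{1+Q^2(I+\sqrt I)}{\sqrt{w_t}}.\label{e:inc2}
\end{align}
For the Gaussian flow, (\ref{e:inc1}) with $Q=1$ also holds up to the first time at which $|\Delta_t|\ge1$.
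\end{lemma}
\begin{proof}
Before $\tau$ we have $\mx G\le2|m|$ and $\sum_y|G_{xy}|^2\le2Qa$. A flip at $e=(i,j)$ changes $G$ by $G\Theta_eG$, where $\Theta_e=\sum_{s\ge1}(2H_e)^sJ_e(GJ_e)^{s-1}$. This matrix is supported on $\{i,j\}^2$, and the series converges geometrically. Use the identities $GHG=G+zG^2$ and $\sum_ec_eJ_eGJ_e=\Tr G+G$ in (\ref{e:gen}). For both flows we get
\begin{equation}\label{e:sde}
dX=\Big\{\Delta G^2+\frac1\rho\Big(\frac1nG^3+G\Theta G\Big)\Big\}dt+d\mathcal N ,
\end{equation}
where $\mathcal N$ is a martingale. Here $\Theta=0$ for the Gaussian flow, and for the flip flow
\[
\Theta=-\frac1n\operatorname{diag}(G_{ii})+\frac14\sum_e\sum_{s\ge3}(2H_e)^sJ_e(GJ_e)^{s-1}.
\]

\emph{Drift.} The off-diagonal entries of $\Theta$ are $O(|m|^2n^{-3/2})$, so its off-diagonal part has Frobenius norm $O(|m|^2n^{-1/2})$. For $e=(i,j)$ with $i\ne j$, the $(i,i)$ entry of $J_eGJ_eGJ_e$ is $2G_{jj}G_{ij}$. Hence
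\[
|\Theta_{ii}|\le\frac{C|m|}n+\frac{C|m|}{n^{3/2}}\sum_j|G_{ij}|\le\frac{C|m|(1+\sqrt{Qa})}n\le\frac{C\sqrt Q}{n\eta}.
\]
Now use $\fr{G^2}\le\sqrt{2nQa}/\eta$, $|m|^2\sqrt a\le a$ and $|m|n^{-1/2}\le\rho/\sqrt w$. They give
\[
\rho^{-1}|\av{G\Theta G}|\le CQ^2a/w,\qquad \rho^{-1}\mx{G\Theta G}\le2Qa\|\Theta\|/\rho\le CQ^2a/\sqrt w .
\]
Also $\mx{G^3}/(n\rho)\le2Qa/w$ and $\mx{\Delta G^2}\le2Qa|\Delta|$. Since $w$ decreases, the integrals of these terms are within the claimed bounds.

\emph{Martingale.} The entries of $\Theta_e-2H_eJ_e$ are $O(1/n)$. So for every matrix $Z$,
\[
|\Tr\Theta_eZ|\le Cn^{-1/2}\mx Z,\qquad\sum_e|\Tr\Theta_eZ|^2\le Cn^{-1}\fr Z^2 .
\]
The second bound also controls the quadratic variation of the Gaussian flow, which has no jumps. Taking $Z=G^2/(n\rho)$, we see that $\av{\mathcal N}$ has jumps at most $CQn^{-1/2}/w$ and quadratic variation of rate at most $CQa/w^2$. Taking $Z_{ji}=G_{xi}G_{jy}/\rho$, we see that $\mathcal N_{xy}$ has jumps at most $C/\sqrt w$ and rate at most $CQ^2a/w$. Apply Freedman's inequality to the stopped martingales, up to time $T$ and up to each of the $O(\ell)$ times at which $w_0/w_t$ is a power of two. This proves (\ref{e:inc1}) and (\ref{e:inc2}).

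For the Gaussian flow, the proof of (\ref{e:inc1}) used only the bound $\im\av G\le2Q\rho$. This gives the last claim.
\end{proof}

For $\Lambda\ge\ell^{11}$ we write $\Lambda'=e^{1/\ell}\Lambda+\ell^{11}$.

\begin{lemma}\label{l:char}
Let $\Lambda\ge\ell^{11}$ and consider a characteristic with $w_T\ge\Lambda^3$.
\begin{enumerate}
\item[(a)] For either flow, if (\ref{e:reg}) holds at time $0$, then w.v.h.p. it holds at time $T$ with $\Lambda'-1$ in place of $\Lambda$.
\item[(b)] For the Gaussian flow, if only $|\Delta_0|\le\Lambda/w_0$ is assumed, then w.v.h.p. each $\im G_{xx}/\rho$ grows by a factor of at most $2$ between times $0$ and $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $Q=1$, and stop also when $|\Delta|\ge\ell^{-2}$. Until then, $|\av{G^2}|\le\im\av G/\eta\le(1+\ell^{-2})a$. As $I\le\ell$, the bound (\ref{e:inc1}) gives
\[
|\Delta_t|\le\frac\Lambda{w_0}+\frac{C\ell^9}{w_t}+(1+\ell^{-2})\int_0^ta|\Delta|\,ds .
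\]
The Gronwall factor from time $s$ to time $t$ is $(w_s/w_t)^{1+\ell^{-2}}\le e^{1/\ell}w_s/w_t$. Hence $|\Delta_t|\le(e^{1/\ell}\Lambda+C\ell^{10})/w_t$. Since $\int_0^t(a/w)\,ds\le1/w_t$, the bound (\ref{e:inc2}) then gives $\mx{X_t}\le(\Lambda+C\ell^9)/\sqrt{w_t}$. Both estimates hold at the stopping time itself and lie strictly below the thresholds. So the process is not stopped by time $T$.

(b) The same argument, stopped only when $|\Delta|\ge\ell^{-2}$, gives $|\Delta_t|\le\Lambda'/w_t$ on $[0,T]$. Put $y=\im G_{xx}/\rho>0$. By (\ref{e:sde}) and the Ward identity, $y$ has drift at most $(|\Delta|+1/w)ay$ and quadratic variation of rate at most $Cay^2/w$. By It\^o's formula, w.v.h.p.
\[
\ln(y_T/y_0)\le(\Lambda'+1)/w_T+C\ell^8/\sqrt{w_T}=o(1).\qedhere
\]
\end{proof}

To exclude outlying eigenvalues we use the condition
\begin{equation}\label{e:out}
\im\av{G}\le5\rho\quad\text{and}\quad\mx G\le2\qquad\text{whenever } w=1/20,\ \ u\ge v,\ \ |z|\le n^3 .
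\end{equation}
If $\|H\|\le n$, its first half implies $\|H\|\le\chi(v)$, even with $6$ in place of $5$. Indeed, let $\lambda$ be an eigenvalue with $|\lambda|>\chi(v)$. The point $z=\lambda+i\eta$ with $w=1/20$ has $u\ge v$, and there $\im\av G\ge1/(n\eta)=20\rho$. Put
\[
u_*=(12\omega)^7n^{-1/3}.
\]

\begin{lemma}\label{l:prop}
Let $H_0$ be $(\Lambda,v)$-regular, with $\ell^{11}\le\Lambda\le\ell^{13}/3$ and $\|H_0\|\le\sqrt n$. Run either flow for a time $t\le24\ell$.
\begin{enumerate}
\item[(a)] W.v.h.p., $H_t$ is $(\Lambda',(v-t)_+)$-regular and $\|H_t\|\le n$.
\item[(b)] If moreover $v\ge u_*$, $\|H_0\|\le\chi(v)$ and $t\ge3v$, then w.v.h.p. $H_t$ satisfies (\ref{e:out}) with $u_*$ in place of $v$. In particular $\|H_t\|\le\chi(u_*)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The norm bound in (a) is clear. The rest of (a) follows from Lemma \ref{l:char}(a), applied to the characteristics that end at the points of a net.

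For (b), put $Q=12\omega$. We first make one short step. Suppose that at some time the matrix is $(\ell^{13},v')$-regular and has norm at most $\chi(v')$, where $v'\ge u_*$. Let $h=Q^{-8}\min(v',1)$ and $T\in[2h,4h]$. We claim that after a further time $T$, w.v.h.p., (\ref{e:out}) holds with $v'-h$ in place of $v$.

Take a point with $w=1/20$ and $u\ge v'-h$, and let $z_0$ be the start of the characteristic that reaches it in time $T$. Then $u_0\ge v'+h$ and $I\le T/(v'-h)\le Q^{-7}$, so $1/20\le w_0\le1/10$. With $\bar u=\min(u_0,1)$, formulas (\ref{e:geo}) give $\sin^2\theta\le C/(n\bar u)$ and
\[
|\re z_0|-\chi(v')\ge\chi(u_0)\Big(ch\bar u-\frac C{n\bar u}\Big),\qquad\eta_0\le C\chi(u_0)\sqrt{\bar u/n}.
\]
We have $h\sqrt{n\bar u}\ge Q^{5/2}$ and $hn\bar u^2\ge Q^{13}$. It follows that $|\re z_0|-\chi(v')\ge\omega\eta_0$.

Let $z'=\re z_0+i\omega\eta_0$. For $|\lambda|\le\chi(v')$ and $\zeta$ on the segment from $z_0$ to $z'$, we then have $|\lambda-\zeta|^{-2}\le2|\lambda-z'|^{-2}$. Thus $a(z_0)/2\le a(z')\le a(z_0)$, and $w(z')\ge\omega^2w_0/2\ge\omega$. Regularity at $z'$ now gives $\sum_y|G_{xy}(\zeta)|^2\le4a(z_0)$ on the segment. In particular $\im\av{G(z_0)}\le4\rho_0$. Integrating the derivatives of $G$ and $m$ along the segment,
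\[
\mx{G(z_0)-m(z_0)}\le\rho(z')+5a(z_0)\,\omega\eta_0\le6\omega\rho_0 ,
\]
that is, $\mx{X_0}\le Q/2$. Lemma \ref{l:inc} applies because $Q\rho/|m|=Q\sin\theta=o(1)$. By (\ref{e:inc2}), the entries of $X$ move by at most $C\ell^8<Q/2$, so $\tau>T$. By (\ref{e:inc1}), $|\Delta_T-\Delta_0|\le2Q^2I+C\ell^8Q^{-3/2}=o(1)$. At the final point we therefore have $\im\av G\le(4+o(1))\rho$ and $\mx G\le1+o(1)$. A net proves the claim.

Now start from $v'=v$. Make steps of duration $2h$, each replacing $v'$ by $\max(v'-h,u_*)$. At time $s$ we have $v'\ge v-s$, so part (a) supplies the regularity needed for the next step. The value $u_*$ is reached by time $2v$. The remaining time is at least $u_*$. Divide it into steps of durations in $[2h,4h]$, keeping $v'=u_*$. There are at most $n$ steps in all, and (b) follows.
\end{proof}

A matrix of norm at most $\sqrt n$ is $(\ell^{11},8\ell)$-regular, since $u\ge8\ell$ forces $|z|\ge n^3$. The uniform law on $S_n$ and the GOE are stationary for the two flows. Lemma \ref{l:prop} with $t=24\ell$ therefore shows that
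\begin{equation}\label{e:stat}
\text{these two ensembles are w.v.h.p. $((\ell^{11})',0)$-regular and satisfy (\ref{e:out}) with $v=u_*$.}
\end{equation}

\subsection{Small Gaussian Perturbations}
We treat two cases together. In the \emph{bulk case}, $E$ lies in a fixed compact interval $\mathcal I\subset(-2,2)$ and $\delta=1/n$. In the \emph{edge case}, $E=2$ and $\delta=n^{-2/3}$. Put
\[
R=\omega^{16},\qquad K=\omega^{26}.
\]
A \emph{test function} is a function $f$ supported in $[-R,R]$ whose $C^2$ norm is bounded by a constant. Define
\[
Y_{f,E}(H)=\sum_if\big((\lambda_i(H)-E)/\delta\big),\qquad \widetilde B=e^{-t/2}B+\sqrt{1-e^{-t}}\,W,\qquad t\asymp Kn\delta^2 .
\]
By orthogonal invariance, the law of the spectrum of $\widetilde B$ depends only on the spectrum of $B$.

\begin{lemma}\label{l:edge}
In the edge case, let $B$ be regular with $\|B\|\le\chi(u_*)$. The spectrum of $\widetilde B$ can be coupled with that of a GOE matrix so that, for every test function, the two values of $Y_{f,2}$ differ by $O(1/\omega)$ in each $L^p$.
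\end{lemma}
\begin{proof}
Let $B'$ be an independent GOE matrix, so that $\widetilde{B'}$ is also a GOE matrix. By (\ref{e:stat}) we may condition on $B'$ and assume that it satisfies the same hypotheses as $B$. Let $d_i$ and $d_i'$ be the ordered eigenvalues of $B$ and $B'$. For $0\le\nu\le1$, let $D_\nu$ be diagonal with entries $d_i(\nu)=(1-\nu)d_i+\nu d_i'$, and use the same $W$ for all $\widetilde D_\nu$. The function $F_{D_\nu}$ lies between $F_B$ and $F_{B'}$. By Lemma \ref{l:cons} and integration by parts, $D_\nu$ satisfies $|\Delta|\le C\omega/w$ for all $z$.

Let $z=2+i\eta$ with $\eta=R\delta$. There $\rho\asymp u\asymp\sin\theta\asymp\sqrt\eta$ and $w\asymp\omega^{24}$. Let $z_0$ be the start of the characteristic that reaches $z$ at time $t$. Since $\sqrt\eta=o(t)$ and $u_*=o(t)$, formulas (\ref{e:geo}) give $\re z_0-\chi(u_*)\ge ct^2$ and $\eta_0\le Ct\sqrt\eta$. Write $P(x)=\im(x-z_0)^{-1}$.

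We have $|f'((x-2)/\delta)|\le C\eta\im(x-z)^{-1}$ for all real $x$. By Lemma \ref{l:char}(b) with $\Lambda=C\omega$, for each $\nu$, w.v.h.p.,
\[
\Big|\frac d{d\nu}Y_{f,2}(\widetilde D_\nu)\Big|\le CR\sum_i|d_i'-d_i|\,\im\big[(\widetilde D_\nu-z)^{-1}\big]_{ii}\le CR\sum_i|d_i'-d_i|\,P(d_i(\nu)).
\]
The left side is always at most $n^C$. The integral of the right side over $\nu$ is
\[
CR\int n|F_B(x)-F_{B'}(x)|\,P(x)\,dx\le CR\omega\int_{-\infty}^{\chi(u_*)}P(x)\,dx\le\frac{CR\omega\sqrt\eta}t\le\frac C\omega .
\]
Minkowski's inequality completes the proof.
\end{proof}

\begin{lemma}\label{l:bulk}
In the bulk case, fix $f\in C_c^\infty(\mathbb R)$. Every moment of $\sum_if(nf_{sc}(E)(\lambda_i(\widetilde B)-E))$ converges to the corresponding moment for $\mathrm{Sine}_1$, uniformly over $E\in\mathcal I$ and over regular $B$.
\end{lemma}
\begin{proof}
It suffices to treat an arbitrary sequence of pairs $(E,B)$. The spectrum of $n(\widetilde B-E)$ is distributed as that of $A=D+\sigma Z$. Here $Z=\sqrt n\,W$, $\sigma^2=n(1-e^{-t})\asymp K$, and $D$ is diagonal with entries $d_i=n(e^{-t/2}\lambda_i(B)-E)$. By Lemma \ref{l:cons}, for $r\ge\omega$,
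\begin{equation}\label{e:count}
\#\{i:|d_i|\le r\}\le Cr,\qquad\sum_{|d_i|>r}|d_i|^{-1}\le C\ell,\qquad\sum_{|d_i|>r}d_i^{-2}\le C/r .
\end{equation}
Put $L=K^{14}$. Split $A$ into the block $A_{\rm in}$ on the $N$ indices with $|d_i|\le L$, the complementary block $A_{\rm out}$, and the off-diagonal block $\sigma Y$. The three blocks are independent, and $Y$ has independent standard Gaussian entries.

\emph{Step 1: distant indices create no small eigenvalues.} Restrict $D$ and $Z$ to a fixed set of indices with $|d_i|>K^2$. The norm of $\sigma|D|^{-1/2}Z|D|^{-1/2}$ has mean $O(\sqrt{\ell/K})$ by Chevet's inequality, and it is $O(K^{-3/2})$-Lipschitz in $Z$. It is therefore at most $1/4$ w.v.h.p. We apply this to the sets $\{K^2<|d_i|\le L\}$ and $\{|d_i|>L\}$. Let $A'$ be a principal submatrix of $A$ with indices in one of these sets, all satisfying $|d_i|>r$, where $r\ge K^2$. A Neumann series gives
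\begin{equation}\label{e:neu}
\big\||D|^{1/2}(A'-x)^{-1}|D|^{1/2}\big\|\le2\qquad\text{for }|x|\le r/4 .
\end{equation}
By interlacing and (\ref{e:count}), $A_{\rm in}$ has at most $Cr$ eigenvalues in $[-r,r]$ for each $r\ge K^2$. Also, for $|x|\le L/4$, the matrix $T(x)=(A_{\rm out}-x)^{-1}$ satisfies $|\Tr T(x)|\le C\ell$ and $\fr{T(x)}^2\le C\ell/L$. Put $\beta=\sigma^2\Tr T(0)=O(K\ell)$, and let $\mu_1\le\dots\le\mu_N$ be the eigenvalues of $A_{\rm in}-\beta$. Then
\begin{equation}\label{e:S}
\sum_i(1+|\mu_i|)^{-1}\le CK^2 .
\end{equation}

\emph{Step 2: the outer block only shifts the spectrum.} Condition on $A_{\rm in}$ and $A_{\rm out}$, and work in an eigenbasis of $A_{\rm in}$. For $x$ in a fixed bounded interval, the Schur complement of $A_{\rm out}-x$ in $A-x$ is
\[
\operatorname{diag}(\mu_i)-x-\mathcal R(x),\qquad\mathcal R(x)=\sigma^2Y^\top T(x)Y-\beta .
\]
We have $|\Tr T(x)-\Tr T(0)|\le C\ell/L$. So the Hanson--Wright inequality gives $\mx{\mathcal R(x)}\le\ell^9K^{-6}$ w.v.h.p., for all $x$ in a grid of mesh $K^{-3}$. By Cauchy--Schwarz and (\ref{e:S}), every real vector $y$ satisfies
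\[
|y^\top\mathcal R(x)y|\le\ell^9K^{-6}\|y\|_1^2\le K^{-3}\sum_i(1+|\mu_i|)y_i^2 .
\]
By (\ref{e:neu}), the number $n_0$ of eigenvalues of $A_{\rm out}$ below $x$ does not depend on $x$. Since inertia is additive over a Schur complement,
\[
\#\{i:\mu_i<x-CK^{-3}\}\le\#\{i:\lambda_i(A)<x\}-n_0\le\#\{i:\mu_i<x+CK^{-3}\}.
\]
Thus, in a bounded interval, the eigenvalues of $A$ match the $\mu_i$ to within $CK^{-3}$. By (\ref{e:S}) there are $O(K^2)$ of them. Hence the statistic in the lemma differs from $\sum_if(f_{sc}(E)\mu_i)$ by $O(1/K)$ w.v.h.p., and therefore also in each $L^p$.

\emph{Step 3: the inner block.} Write $A_{\rm in}/N=V+\sqrt s\,W_N$, where $V$ has entries $d_i/N$ and $s=\sigma^2/N$. Then $m_V(\zeta/N)=\sum_{|d_i|\le L}(d_i-\zeta)^{-1}$. The same sum over all indices equals $e^{t/2}\av{G(e^{t/2}(E+\zeta/n))}$, where $G$ is the resolvent of $B$. Regularity and (\ref{e:count}) give
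\begin{equation}\label{e:mV}
\im\sum_{|d_i|\le L}\frac1{d_i-\zeta}=\pi f_{sc}(E)+o(1)+O\Big(\frac{\im\zeta}L\Big)\qquad\text{for }|\re\zeta|\le L/2,\quad\omega^2\le\im\zeta\le L .
\end{equation}
Taking $\zeta=icL$ with a small $c$ shows that $N\asymp L$. For $cL\le\im\zeta\le10N$ and $|\re\zeta|\le L/2$, the left side is then trivially of order one. Thus $V$ satisfies the hypotheses of Lemma \ref{l:lsy} with
\[
g=N^{-27/28},\qquad s\asymp N^{-26/28},\qquad\bar g=N^{-1/4},\qquad\varepsilon=1/30 .
\]
Condition on $A_{\rm out}$ only, and apply that lemma at $E'=\beta/N=o(\bar g)$. Together with Lemma \ref{l:goe}, it shows that the correlation functions of the points $f_s(E')\mu_i$ converge to those of $\mathrm{Sine}_1$. So do the moments of their smooth linear statistics.

It remains to show that $f_s(E')=f_{sc}(E)+o(1)$. For $z=E'+i\eta$ with $\eta\downarrow0$, put $\hat z=z+sm_s(z)$. The imaginary part of the equation for $m_s$ gives $sN^{-1}\sum_i|V_{ii}-\hat z|^{-2}<1$. Hence $|\hat z-z|\le\sqrt s=o(\bar g)$. Also $\im\hat z>g$, since otherwise the left side would be at least $s\im m_V(\re\hat z+ig)/g\to\infty$. So (\ref{e:mV}) applies at $\zeta=N\hat z=o(L)$ and gives $\im m_s(z)=\pi f_{sc}(E)+o(1)$.
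\end{proof}

\subsection{Proofs of the Main Results}\label{a:main}
For $j\ge2$, the ideal version of the $j$-th layer is the flip flow run for the time $-2\ln(1-2^{1-j})\in[4\cdot2^{-j},6\cdot2^{-j}]$. Put $u_j=2^{-j-1}$. By Lemma \ref{l:mask}, for $1\le j<b$ the layers after the $j$-th together form a $(k,q)$-mask that is independent of $\A^{(j)}$. Its density $q$ and the duration $t_j$ of its ideal version satisfy
\begin{equation}\label{e:tail}
q\le2u_j,\qquad4u_j\le t_j\le12u_j .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:local}]
Let $\Lambda_0=\ell^{11}$ and $\Lambda_j=e^{3/\ell}(\Lambda_{j-1}+\ell^{11})$. Since $b\le2\ell$, we have $\Lambda_b\le C\ell^{12}$. We prove by induction that, outside an event of probability at most $jn^Ce^{-2\ell^2}$,
\begin{equation}\label{e:ind}
\A^{(j)}\text{ is $(\Lambda_j,u_j)$-regular, and }\|\A^{(j)}\|\le\chi(u_j)\text{ if }u_j\ge u_* .
\end{equation}
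Condition on the earlier layers and make the $j$-th layer ideal. W.v.h.p. the resulting matrix is $(\Lambda_{j-1}',0)$-regular, and if $u_j\ge u_*$ it satisfies (\ref{e:out}) with $v=u_*$. For $j=1$ this is (\ref{e:stat}). For $j\ge2$ it follows from the induction hypothesis and Lemma \ref{l:prop}, because the layer lasts at least $4u_{j-1}$.

Consider any point covered by these bounds that has depth at least $u_j$. There $\mx G\le2$ and
\[
2^{-j}n^{-1}\fr G^2\le5\cdot2^{-j}a\le5\cdot2^{-j}/u_j=10 .
\]
So Lemma \ref{l:transfer}(b) applies with $M=2$ and $\kappa=10$. We use it on a net, for $w\Delta/\Lambda_{j-1}'$ and $\sqrt w\,X_{xy}/\Lambda_{j-1}'$ at the points with $w\ge\omega$, and for $\im\av G/(5\rho)$ at the points with $w=1/20$. It shows that these bounds hold for the actual layer with the loss of a factor $e^{1/\ell}$. This proves (\ref{e:ind}).

By (\ref{e:geo}), $w\ge\omega$ implies $u\ge\omega/n\ge u_b$. Hence $\A_n=\A^{(b)}$ is regular, and Lemma \ref{l:cons} gives all the claims except the bound on the norm.

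For the norm, let $j$ be the last index with $u_j\ge u_*$, and treat all later layers as one mask. By (\ref{e:tail}) and Lemma \ref{l:prop}(b), its ideal version yields (\ref{e:out}) with $v=u_*$. Since $q\le4u_*$, Lemma \ref{l:transfer}(b) applies with $\kappa=20$. Thus $\|\A_n\|\le\chi(u_*)\le2+\omega^{15}n^{-2/3}$.
\end{proof}

In the bulk or the edge case, now choose $j$ with $2u_j\le Kn\delta^2<4u_j$. Let $B$ be obtained by running the flip flow from $\A^{(j)}$ for the time $3u_j$, and put $t=t_j-3u_j\asymp Kn\delta^2$. By (\ref{e:ind}) and Lemma \ref{l:prop}, with probability at least $1-e^{-\ell^2}$ the matrix $B$ is $(C\ell^{12},0)$-regular, and in the edge case also $\|B\|\le\chi(u_*)$. All the statistics below are bounded by powers of $n$, so exceptional events of this size do not affect their moments.

\begin{lemma}\label{l:comp}
Fix $p$. Uniformly in the energies $E_i$ and the test functions $f_i$,
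\[
\E\prod_{i\le p}Y_{f_i,E_i}(\A_n)=\E\prod_{i\le p}Y_{f_i,E_i}(\widetilde B)+o(1),
\]
provided that $p=1$ or that the variables $Y_{f_i,E_i}(\widetilde B)$ are bounded in $L^{2p}$.
\end{lemma}
\begin{proof}
\emph{Step 1: smoothing.} Let $\epsilon=\omega^{-25}$, and let $f^\epsilon$ be the convolution of $f$ with the Poisson kernel of width $\epsilon$. The corresponding statistic is
\[
Y^\epsilon_{f,E}(H)=\frac\delta\pi\int f(x)\,\im\Tr G(E+\delta x+i\delta\epsilon)\,dx .
\]
A test function satisfies $|f-f^\epsilon|(x)\le C\epsilon R^2/(R^2+x^2)$. Within distance $2R\delta$ of $E$ we have $\rho\le C\sqrt R/(n\delta)$. So for regular $H$, the bound (\ref{e:micro}) gives
\begin{equation}\label{e:sm}
|Y_{f,E}-Y^\epsilon_{f,E}|\le C\epsilon R\delta\,\im\Tr G(E+iR\delta)\le C\epsilon R^{3/2}=C/\omega .
\end{equation}
At the points $E+\delta x+i\delta\epsilon$ with $|x|\le R$, it gives
\begin{equation}\label{e:ap}
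\mx G\le\omega^{27},\qquad\im G_{yy}\le\omega^{27}/(n\delta).
\end{equation}
Outside exceptional events, $\A_n$ is regular by Theorem \ref{t:local}, and $\widetilde B$ is regular by Lemma \ref{l:prop}. So $Y-Y^\epsilon\to0$ in every $L^s$ for both matrices. By H\"older's inequality it suffices to show that, for every fixed number of factors, $\Phi=\prod_iY^\epsilon_{f_i,E_i}$ satisfies $\E\Phi(\A_n)-\E\Phi(\widetilde B)\to0$. This statement, applied with $2p$ equal factors, also transfers the $L^{2p}$ bound to $\A_n$.

\emph{Step 2: from the last layers to ideal flips.} Condition on $\A^{(j)}$ and replace the later layers by the ideal mask. This produces $H_t$, the flip flow at time $t$ started from $B$. It is regular w.v.h.p., so it satisfies (\ref{e:ap}). By (\ref{e:tail}),
\[
\frac qn\fr G^2\le Kn\delta^2\cdot\frac{\omega^{27}}{n\delta^2\epsilon}=\omega^{78}.
\]
Since $k\ge\ell^{21}(\omega^{78}+\omega^{108})$, Lemma \ref{l:transfer}(a) gives $\E\Phi(\A_n)-\E\Phi(H_t)\to0$.

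\emph{Step 3: from flips to the Gaussian flow.} Let $\mathcal P_s$ be the semigroup of the Gaussian flow. Then
\[
\E\Phi(H_t)-\E\Phi(\widetilde B)=\int_0^t\E\big[(\mathcal L_F-\mathcal L_G)\mathcal P_{t-s}\Phi\big](H_s)\,ds .
\]
On $S_n$ we have $H_e^2=1/n$. So Taylor's formula in (\ref{e:gen}) gives
\[
|(\mathcal L_F-\mathcal L_G)\Psi(H)|\le\frac1n\sum_i|\partial_{(i,i)}^2\Psi(H)|+\frac C{n^{3/2}}\sum_e\sup_{|y|\le2/\sqrt n}|\partial_e^3\Psi(H+yJ_e)| .
\]
Moreover $\partial_e^r\mathcal P_{t-s}\Phi=e^{-r(t-s)/2}\mathcal P_{t-s}\partial_e^r\Phi$. We must therefore bound $\partial_e^r\Phi(H'+yJ_e)$ for $r=2,3$ and $|y|\le2/\sqrt n$, where $H'$ is obtained from $B$ by running the two flows in succession. By Lemma \ref{l:prop}, $H'$ is regular w.v.h.p. By the resolvent and Ward identities, the bounds (\ref{e:ap}) then hold for $H'+yJ_e$ up to a factor of $2$. Now
\[
\partial_e^r\Tr G=(-1)^rr!\,\Tr\big(J_e(GJ_e)^{r-1}G^2\big),\qquad\mx{G^2}\le\frac{2\omega^{27}}{n\delta^2\epsilon}.
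\]
Hence $|Y^\epsilon|\le\ell^C$ and $|\partial_e^rY^\epsilon|\le\ell^C/(n\delta)$ for $1\le r\le3$. As $n\delta\ge1$, the same bounds hold for $\Phi$. The total error is at most $t\sqrt n\,\ell^C/(n\delta)\le\ell^C\sqrt n\,\delta\le\ell^Cn^{-1/6}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:univ}]
Lemmas \ref{l:goe}, \ref{l:edge}, \ref{l:bulk} and \ref{l:comp} show that all moments of smooth compactly supported linear statistics of $\A_n$ converge to those of $\mathrm{Sine}_1$ in the bulk and of $\mathrm{Airy}_1$ at the edge. The limits are determined by their moments, so the point processes converge in distribution.

For the largest eigenvalue, fix $r\ge1$. Take a test function $0\le f\le1$ that vanishes below $r-1$ and equals $1$ on $[r,\omega^{15}]$. Lemma \ref{l:comp} with $p=1$, Lemmas \ref{l:goe} and \ref{l:edge}, and the norm bound in (\ref{e:cons}) give
\[
\mathbb P\big(n^{2/3}(\lambda_n-2)>r\big)\le Ce^{-cr}+o(1).
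\]
So no point escapes to $+\infty$, and the largest point converges to that of $\mathrm{Airy}_1$.

It remains to prove (\ref{e:gm}). Fix $f\in C_c^\infty(\mathbb R)$, an integer $p\ge1$ and the interval $\mathcal I$. Put
\[
Y_E=\sum_if\big(nf_{sc}(E)(\lambda_i-E)\big),\qquad Z=\int_{\mathcal I}Y_E^p\,dF_{sc}(E).
\]
Condition on $B$. By Lemma \ref{l:bulk}, the mean of $Z(\widetilde B)$ tends to $M_p\int_{\mathcal I}dF_{sc}$, where $M_p$ is the $p$-th moment of the statistic under $\mathrm{Sine}_1$. Each eigenvalue affects $Y_E$ only on an interval of energies of length $O(1/n)$. So $|\partial Z/\partial\lambda_i|\le C\sup_E|Y_E|^{p-1}$, which is at most $\ell^C$ for a regular matrix. The ordered spectrum is a $1$-Lipschitz function of the matrix in the Frobenius norm. The Gaussian Poincar\'e inequality therefore bounds the variance of $Z(\widetilde B)$ by $(2t/n)\,n\ell^C=o(1)$. Lemma \ref{l:comp} transfers the first two moments of $Z$ to $\A_n$. Thus $Z(\A_n)\to M_p\int_{\mathcal I}dF_{sc}$ in probability.

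Now fix the matrix $\A_n$ and draw $E$ from the semicircular law. Letting $\mathcal I$ increase to $(-2,2)$, the method of moments shows that the law of $Y_E$ converges weakly, in probability, to its law under $\mathrm{Sine}_1$. Put $x_i=nF_{sc}(\lambda_i)$ and $y=nF_{sc}(E)$. The point $y$ is uniform on $[0,n]$, and $x_i-y=(1+o(1))\,nf_{sc}(E)(\lambda_i-E)$ when either side is bounded. Approximate the indicator of $(0,s)$ from above and below by smooth functions. We find that the probability over $y$ that $(y,y+s)$ contains no $x_i$ tends to $\Pi(s)$. By (\ref{e:cons}), both $x_1$ and $n-x_n$ are $O(\omega)$, so this probability equals
\[
\frac1n\sum_{i<n}(g_i-s)_++O(\omega/n).
\]
The sum is convex in $s$ and its limit $\Pi$ is differentiable. Hence the right derivatives converge, that is, $n^{-1}\#\{i:g_i>s\}\to-\Pi'(s)$ in probability for each $s>0$. Since $F_{GM}$ is a continuous distribution function with $F_{GM}(0)=0$, the convergence is uniform.
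\end{proof}

\begin{proof}[Proof of Corollary \ref{c:pw}]
Such a matrix is the constant matrix with a $(k,1/2)$-mask applied. Its ideal version is uniform on $S_n$. This is also the law at time $t=Kn\delta^2$ of the flip flow started from a uniform $B$, and $B$ satisfies (\ref{e:stat}). Lemma \ref{l:transfer} applies at all the points used in the proof of Lemma \ref{l:comp}, with $M=\omega^{27}$ and $\kappa=\omega^{52}/(n\delta^2)$, because $k\ge\ell^{C_0}/(n\delta^2)$. Part (b) of that lemma gives (\ref{e:sm}), part (a) gives Step 2, and Step 3 is unchanged. The bound $\chi(u_*)$ on the norm follows from (\ref{e:stat}) and part (b) with $\kappa=5/u_*\le n^{1/3}$. The first two paragraphs of the proof of Theorem \ref{t:univ} now apply.
\end{proof}

\begin{thebibliography}{99}
\bibitem{wigner} E. P. Wigner, ``Characteristic vectors of bordered matrices with infinite dimensions,'' \emph{Ann. of Math.}, vol. 62, 1955.
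\bibitem{mehta} M. L. Mehta, \emph{Random Matrices}, 3rd ed. Elsevier, 2004.
\bibitem{tw} C. A. Tracy and H. Widom, ``On orthogonal and symplectic matrix ensembles,'' \emph{Comm. Math. Phys.}, vol. 177, 1996.
\bibitem{sosh} A. Soshnikov, ``Universality at the edge of the spectrum in Wigner random matrices,'' \emph{Comm. Math. Phys.}, vol. 207, 1999.
\bibitem{tv} T. Tao and V. Vu, ``Random matrices: Universality of local eigenvalue statistics,'' \emph{Acta Math.}, vol. 206, 2011.
\bibitem{eyy} L. Erd\H{o}s, H.-T. Yau, and J. Yin, ``Rigidity of eigenvalues of generalized Wigner matrices,'' \emph{Adv. Math.}, vol. 229, 2012.
\bibitem{beyy} P. Bourgade, L. Erd\H{o}s, H.-T. Yau, and J. Yin, ``Fixed energy universality for generalized Wigner matrices,'' \emph{Comm. Pure Appl. Math.}, vol. 69, 2016.
\bibitem{pw} I. Soloveychik, Y. Xiang, and V. Tarokh, ``Pseudo-Wigner matrices,'' arXiv:1701.05544.
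\bibitem{sxt} I. Soloveychik, Y. Xiang, and V. Tarokh, ``Symmetric pseudo-random matrices,'' \emph{IEEE Trans. Inf. Theory}, vol. 64, pp. 3179--3196, 2018.
\bibitem{chan} C. H. Chan, ``Comment on `Symmetric pseudo-random matrices','' arXiv:2609.30689.
\bibitem{katz} N. M. Katz, \emph{Convolution and Equidistribution}. Princeton University Press, 2012.
\bibitem{st} I. Soloveychik and V. Tarokh, ``On the spectral norms of pseudo-Wigner and related matrices,'' arXiv:1708.04291.
\bibitem{ctx} C. H. Chan, V. Tarokh, and M. Xiong, ``Convergence rate of empirical spectral distribution of random matrices from linear codes,'' arXiv:1902.08428.
\bibitem{aw} M. Ajtai and A. Wigderson, ``Deterministic simulation of probabilistic constant depth circuits,'' in \emph{Proc. FOCS}, 1985.
\bibitem{hlv} E. Haramaty, C. H. Lee, and E. Viola, ``Bounded independence plus noise fools products,'' \emph{SIAM J. Comput.}, vol. 47, 2018.
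\bibitem{kane} D. M. Kane, ``A pseudorandom generator for polynomial threshold functions of Gaussian with subpolynomial seed length,'' in \emph{Proc. CCC}, 2014.
\bibitem{ey} L. Erd\H{o}s and H.-T. Yau, \emph{A Dynamical Approach to Random Matrix Theory}. AMS, 2017.
\bibitem{by} P. Bourgade and H.-T. Yau, ``The eigenvector moment flow and local quantum unique ergodicity,'' \emph{Comm. Math. Phys.}, vol. 350, 2017.
\bibitem{hl} J. Huang and B. Landon, ``Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials,'' \emph{Probab. Theory Related Fields}, vol. 175, 2019.
\bibitem{vsw} P. von Soosten and S. Warzel, ``Random characteristics for Wigner matrices,'' \emph{Electron. Commun. Probab.}, vol. 24, 2019.
\bibitem{ah} A. Adhikari and J. Huang, ``Dyson Brownian motion for general $\beta$ and potential at the edge,'' \emph{Probab. Theory Related Fields}, vol. 178, 2020.
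\bibitem{bourgade} P. Bourgade, ``Extreme gaps between eigenvalues of Wigner matrices,'' \emph{J. Eur. Math. Soc.}, vol. 24, 2022.
\bibitem{lsy} B. Landon, P. Sosoe, and H.-T. Yau, ``Fixed energy universality of Dyson Brownian motion,'' \emph{Adv. Math.}, vol. 346, 2019; arXiv:1609.09011.
\bibitem{aly} A. Adhikari, M. Lemm, and H.-T. Yau, ``Global eigenvalue distribution of matrices defined by the skew-shift,'' arXiv:1903.11514.
\bibitem{al} A. Adhikari and M. Lemm, ``A local law for singular values from Diophantine equations,'' arXiv:2005.04102.
\bibitem{hmy} J. Huang, T. McKenzie, and H.-T. Yau, ``Ramanujan property and edge universality of random regular graphs,'' arXiv:2412.20263.
\bibitem{oai} OpenAI, ``GOE bulk universality for fixed-degree random regular graphs,'' preprint, github.com/openai/math, 2026.
\bibitem{wlz} R. Wang, L. C. Lau, and H. Zhou, ``Derandomizing matrix concentration inequalities from free probability,'' arXiv:2601.08111.
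\bibitem{joffe} A. Joffe, ``On a set of almost deterministic $k$-independent random variables,'' \emph{Ann. Probab.}, vol. 2, 1974.
\bibitem{agz} G. W. Anderson, A. Guionnet, and O. Zeitouni, \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.
\bibitem{dg} P. Deift and D. Gioev, ``Universality at the edge of the spectrum for unitary, orthogonal, and symplectic ensembles of random matrices,'' \emph{Comm. Pure Appl. Math.}, vol. 60, 2007.
\bibitem{shoup} V. Shoup, ``New algorithms for finding irreducible polynomials over finite fields,'' \emph{Math. Comp.}, vol. 54, 1990.
\bibitem{vdg} S. van de Geer, ``Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes,'' \emph{Ann. Statist.}, vol. 23, 1995.
\bibitem{versh} R. Vershynin, \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\end{thebibliography}
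\end{document}
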